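\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\NE}{\overline{\mathsf{NE}}}
\newcommand{\Mov}{\mathsf{Mov}}
\newcommand{\Pic}{\mathsf{Pic}}
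\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Canonical heights for group actions]{Canonical heights for group actions of arbitrary dynamical rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any finitely generated group of automorphisms of a smooth projective variety of dimension $n$ over $\Qbar$. We attach a canonical height $\hh_G$ to $G$. We show that it is comparable to an ample height on a dense invariant open set if and only if $G$ fixes no nonzero movable curve class. This extends a theorem of Hu and Zhong, who treated $G\cong\bZ^{n-1}$. With no assumption on $G$, we prove that the zeros of $\hh_G$ of bounded degree and of height at most $T$ lie on subvarieties of subexponential degree growth, of total degree $O(T^n)$. As applications, we determine the zero locus for all groups of semisimple type, and we obtain results of Kawaguchi--Silverman type.
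\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n\ge1$ over $\Qbar$. By a theorem of Dinh and Sibony \cite{DS04}, an abelian subgroup of $\Aut(X)$ whose nontrivial elements have positive entropy is free of rank at most $n-1$. For a group $G$ attaining this bound, Hu and Zhong \cite[Theorem~1.1]{HZ23} constructed a canonical height. It is a Weil height for a nef and big $\bR$-divisor. Outside an invariant proper closed subset, it has the Northcott property and vanishes exactly on the finite orbits. This generalizes the theory of Silverman \cite{Sil91} and Kawaguchi \cite{Kaw08} on surfaces.

Two other cases are understood. Cantat and Dujardin \cite{CD24} treated non-elementary groups acting on surfaces, using Kawaguchi's heights for systems of morphisms \cite{Kaw06}. For a single cohomologically hyperbolic map, Matsuzawa and Sano \cite{MS26} proved that the periodic points have bounded height on a dense open set; see also \cite{MW24,Xie24}. Each of these results rests on a big divisor that the dynamics expands.

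In this article we drop both commutativity and the condition on the rank. We determine exactly when such a theory exists, and we study the canonical height also when no big divisor is expanded.

Fix an ample divisor $H$ and a Weil height $h_H\ge1$. Let $G\le\Aut(X)$ be generated by a finite set $S=S^{-1}$ containing $\id$. The operator
\[
P\coloneqq\frac1{|S|}\sum_{s\in S}s^*
\]
acts on divisors and on functions. Let $\lambda(G)$ be its spectral radius on $\N^1(X)_\bR$. For a point $x\in X(\Qbar)$ and a curve $\Gamma\subseteq X$, put
\[
\alpha_G(x)\coloneqq\lim_{k\to\infty}\big(P^kh_H(x)\big)^{1/k},\qquad
\delta_G(\Gamma)\coloneqq\lim_{k\to\infty}\big(P^kH\cdot\Gamma\big)^{1/k}.
\]
Both limits exist (see \S\ref{sub:heights}), and we suppress $S$ from the notation. A subvariety is called \emph{null} if $\delta_G(\Gamma)=1$ for all curves $\Gamma$ in it. In particular, points are null. Our main result is the following; Theorems \ref{thm:count} and \ref{thm:orbit} are more precise forms of its last two parts.

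\begin{theorem}\label{thm:A}
Let $X$ be a smooth projective variety of dimension $n$ over $\Qbar$, and let $G$ be any finitely generated group of automorphisms of $X$. There is a function $\hh_G\colon X(\Qbar)\to\bR_{\ge0}$ with $\hh_G=O(h_H)$, whose zero locus is the $G$-invariant set $\{x:\alpha_G(x)=1\}$, and which has the following properties.
\begin{enumerate}
\item The following are equivalent:
\begin{enumerate}
\item $G$ fixes no nonzero movable curve class;
\item there are a $G$-invariant Zariski closed proper subset $Z\subset X$ and $c>0$ such that $h_H\le c\,(\hh_G+1)$ on $(X\backslash Z)(\Qbar)$.
\end{enumerate}
If they hold, then on $(X\backslash Z)(\Qbar)$ the function $\hh_G$ has the Northcott property and vanishes exactly at the points with finite $G$-orbit.

\item For every $d$ there is $C>0$ such that, for all $T\ge2$, the set
\[
\big\{x\in X(\Qbar):[\bQ(x):\bQ]\le d,\ h_H(x)\le T,\ \hh_G(x)\le T^{-C}\big\}
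\]
is contained in a union of null subvarieties of total degree at most $CT^n$.

\item If $\hh_G(x)=0$, then either $G$ acts on the Zariski closure $\overline{Gx}$ through a virtually abelian group, or $x$ lies on a null curve contained in $\overline{Gx}$.
\end{enumerate}
\end{theorem}

We call $\hh_G$ \emph{a canonical height function} associated with $G$. It is the norm of a vector of canonical heights defined by Tate's limit.

\begin{remark}
Part (1) contains \cite[Theorem~1.1]{HZ23}. For a group of maximal dynamical rank, some big class is a sum of common eigenvectors with nontrivial characters \cite{DS04,HZ23}. A fixed movable class is orthogonal to it, and so is zero. Thus (a) holds. Whenever (a) holds, the function equal to $\min\{h_H,c\,\hh_G\}$ outside $Z$ and to $h_H$ on $Z$ is a Weil height for $H$ with all the properties listed in that theorem.

Condition (a) does not require a cohomologically hyperbolic element. For example, let $\mathrm{SO}(2,1;\bZ)$ act on the cube of an elliptic curve. Every element has the eigenvalue $1$. Yet the group is irreducible and unbounded, so it fixes no nonzero semipositive Hermitian form, and (a) holds.
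\end{remark}

\begin{remark}
The definition of $\hh_G$ follows \cite{CS93,Kaw06,KS16a}, and part (1) is a convexity argument. Most of the work goes into (2) and (3). There we estimate interpolation determinants at a $p$-adic place, in the manner of Bombieri--Pila \cite{BP89} and Heath-Brown \cite{HB02}. Masser's count of small points on abelian varieties \cite{Mas84} is an earlier model. We apply the method to the divisors $H+\theta^{-m}P^mH$, and the point is that the resulting bound does not depend on their volume. A zero estimate in the style of Ein--Lazarsfeld--Nakamaye \cite{ELN96} then produces the subvarieties. For (3) we also use the $p$-adic flows of Bell and Poonen \cite{Bel06,Poo14}, as Cantat and Xie did in \cite{CX18}.
\end{remark}

We say that $G$ is \emph{of semisimple type} if the Zariski closure of its image in $\GL(\N^1(X)_\bR)$ has semisimple identity component. As a first application, we describe the zero locus of $\hh_G$ completely for these groups, with no exceptional set.

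\begin{corollary}\label{cor:ss}
Suppose that $G$ is of semisimple type, and let $x\in X(\Qbar)$. Then $\hh_G(x)=0$ if and only if $G$ fixes an ample numerical class on $\overline{Gx}$. In particular, if $G$ has infinite image in $\GL(\N^1(X)_\bR)$, then heights grow exponentially along every Zariski dense orbit.
\end{corollary}

Such groups can fix movable classes. An example is the special orthogonal group of $x^2+y^2-\sqrt2z^2$ over $\bZ[\sqrt2]$, acting on the sixth power of an elliptic curve: the conjugate quadratic form is definite.

The Kawaguchi--Silverman conjecture \cite{KS16b} predicts that the arithmetic degree $\alpha_f(x)$ of a Zariski dense orbit equals the first dynamical degree $\lambda_1(f)$. Our second application concerns its analog for groups.

\begin{corollary}\label{cor:KSC}
Suppose that $G$ is not virtually abelian and that $Gx$ is Zariski dense. Then $\alpha_G(x)=\lambda(G)$, unless $x$ lies on a curve $\Gamma$ with $\delta_G(\Gamma)<\lambda(G)$. If $G$ acts irreducibly on $\N^1(X)_\bQ$, there is no such curve.
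\end{corollary}

For a single map, we bound the set of all possible exceptions to the conjecture. Compare the non-density conjectures of \cite{Shi19,MMSZ23}, and note that $X$ has exponentially many points of height at most $T$ and degree at most $d$, once $d$ is large.

\begin{corollary}\label{cor:sparse}
Let $f$ be a surjective endomorphism of $X$ with $\lambda_1(f)>1$, and fix $d$. The points $x$ with $[\bQ(x):\bQ]\le d$, $h_H(x)\le T$ and $\alpha_f(x)<\lambda_1(f)$ lie on subvarieties of total degree $O(T^n)$, all of whose curves have degree growth rate less than $\lambda_1(f)$. If the characteristic polynomial of $f^*$ on $\N^1(X)_\bQ$ is irreducible, there are only $O(T^n)$ such points.
\end{corollary}

Section \ref{sec:prelim} introduces the heights and the local estimates that we need. Section \ref{sec:construction} constructs subvarieties through points of small height. Section \ref{sec:groups} applies this construction to group actions and proves the results above.

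\begin{remark}[What remains open]
The ideal statement is that $\alpha_G(x)=\lambda(G)$ for every group and every Zariski dense orbit. We do not prove this. Corollary \ref{cor:KSC} leaves two cases: virtually abelian groups, and points on curves of small degree growth. In particular, we do not settle the Kawaguchi--Silverman conjecture for a single automorphism.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

For the sake of induction we allow $X$ to be disconnected, of pure dimension $n$, except in \S\ref{sub:criterion}. We let $S$ be any nonempty finite family of endomorphisms of $X$, and define $P$ as before. By \emph{the group case} we mean that $S=S^{-1}$ contains the identity and generates a group $G$ acting on $X$, not necessarily faithfully. We write $\Mov(X)\subseteq\NE(X)$ for the closed cones of movable and of effective curve classes.

Replacing $H$ by a multiple, we assume that $H$ defines an embedding $X\subseteq\bP^N$, that $T_X\otimes H$ is globally generated, and that $H^1(X,H)=0$. Let $h=h_H$ be $1$ plus the naive logarithmic height. Choose a number field $K$ over which the embedding, the components of $X$, the members of $S$ and generators of $\N^1(X)$ are defined. The letters $c$ and $C$ denote positive constants that may change from line to line.

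\subsection{Canonical heights and growth rates}\label{sub:heights}

The space $V\coloneqq\Pic(X_K)\otimes\bR$ is finite-dimensional by the Mordell--Weil and N\'eron--Severi theorems. Fix a norm on $V$ and a linear choice of Weil heights $B\mapsto h_B$. Then
\begin{equation}\label{eq:weil}
|h_B|\le C\|B\|\,h,\qquad |Ph_B-h_{PB}|\le C\|B\|.
\end{equation}
For $a\ge1$, write $V=V^{\le a}\oplus V^{>a}$ according to the moduli of the eigenvalues of $P$. There is $b>a$ such that $\|P^{-k}\|=O(b^{-k})$ on $V^{>a}$. By \eqref{eq:weil} and a telescoping sum, the limit
\[
\hh_B\coloneqq\lim_{k\to\infty}P^kh_{P^{-k}B}\qquad(B\in V^{>1})
\]
exists. It is linear in $B$, and it satisfies $\hh_B=h_B+O(1)$ and $P\hh_B=\hh_{PB}$.

\begin{definition}
Put $\hh_a(x)\coloneqq\max\{|\hh_B(x)|:B\in V^{>a},\ \|B\|\le1\}$. In the group case, put $\hh_G\coloneqq\hh_1$.
\end{definition}

\begin{lemma}\label{lem:growth}
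Let $\theta>a\ge1$, and let $b$ be as above. There are $C,\Lambda>1$ such that, for all $k\ge0$,
\begin{equation}\label{eq:growth}
C^{-1}b^k\,\hh_a\le P^kh\le C\theta^kh+C\Lambda^k\,\hh_a.
\end{equation}
The limit $\alpha(x)\coloneqq\lim_k(P^kh(x))^{1/k}$ exists, and $\alpha(x)\le a$ if and only if $\hh_a(x)=0$. In the group case, $\alpha$ is $G$-invariant and $\alpha\le\lambda(G)$.
\end{lemma}

\begin{proof}
The first inequality follows from $\hh_B=P^k\hh_{P^{-k}B}$ and \eqref{eq:weil}. For the second, write $h=h_{B'}+\hh_{B''}+O(1)$ with $B'\in V^{\le a}$ and $B''\in V^{>a}$. Then use
\[
P^kh_{B'}=h_{P^kB'}+O\Big(\sum_{j<k}\|P^jB'\|\Big),\qquad P^k\hh_{B''}=\hh_{P^kB''}.
\]
So the upper limit and the lower limit of $(P^kh(x))^{1/k}$ are each at most $a$ exactly when $\hh_a(x)=0$. Hence they agree.

In the group case, $P^kh(sx)\le|S|\,P^{k+1}h(x)$ for $s\in S$, which gives the invariance. Let $a>\max\{\lambda(G),\sqrt{\alpha(x)}\}$. The classes in $V^{>a}$ are numerically trivial, so their heights are $O(\sqrt h)$ \cite[Theorem~B.5.9]{HS00}. By concavity of the square root, $\hh_a(x)\le Cb^{-k}\sqrt{P^kh(x)}\to0$. Thus $\alpha(x)\le a$, and it follows that $\alpha(x)\le\lambda(G)$.
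\end{proof}

The same reasoning applies to a class $\gamma\in\NE(X)$. Since $C\|B\|H\pm B$ is nef and $P$ preserves nefness,
\begin{equation}\label{eq:curve}
|B\cdot\gamma|\le Cb^{-k}\|B\|\,(P^kH\cdot\gamma)\qquad(B\in V^{>a}).
\end{equation}
Hence $P^kH\cdot\gamma$ has exponential growth rate at most $a$ if and only if $\gamma$ is orthogonal to $V^{>a}$. We then call $\gamma$ \emph{$a$-slow}. The $a$-slow classes form a closed face $\cF_a$ of $\NE(X)$. It is stable under $s_*$ for $s\in S$, because $P^kH\cdot s_*\gamma\le|S|\,P^{k+1}H\cdot\gamma$.

A subvariety $Y$ is \emph{$a$-slow} if all its curves are. If $\dim Y\ge1$, this holds if and only if $H^{\dim Y-1}\cdot Y\in\cF_a$, since every curve in $Y$ is a component of a complete intersection in $Y$. In the group case, null means $1$-slow.

\begin{lemma}\label{lem:liouville}
Let $a<\theta<b$. There is $C_0$ with the following property. Let $\gamma$ be an effective $1$-cycle with integer coefficients. If
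\[
(H+\theta^{-m}P^mH)\cdot\gamma\le\Delta\quad\text{and}\quad m\ge C_0\log(2+\Delta),
\]
then $\gamma$ is $a$-slow.
\end{lemma}

\begin{proof}
The operator $P$ is defined over $\bQ$, so $V^{>a}$ has a basis of classes $B$ with real algebraic coefficients. The number $B\cdot\gamma$ lies in a fixed number field and has bounded denominator, and its conjugates are $O(\Delta)$. So either it is zero or $|B\cdot\gamma|\ge(2+\Delta)^{-C}$. On the other hand, $|B\cdot\gamma|\le C(\theta/b)^m\Delta$ by \eqref{eq:curve}.
\end{proof}

\subsection{Distances and charts}

For a place $v$ of a number field $K'\supseteq K$, let $n_v=[K'_v:\bQ_v]/[K':\bQ]$. Let $\|\cdot\|_v$ be the sup norm, and let $d_v$ be the chordal distance on $\bP^N(\bC_v)$. The members of $S$ are $\Lambda_v$-Lipschitz on $X(\bC_v)$ \cite{Sil87}. Here $\Lambda_v\ge1$ depends only on the place of $K$ below $v$. Call a finite place of $K$ \emph{good} if $X\subseteq\bP^N$ has smooth reduction there and the members of $S$ extend to the integral model. Almost all places are good, and at those we take $\Lambda_v=1$.

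\begin{definition}
A \emph{chart} at $x\in X(K')$ is a formal parametrization $\varphi(t_1,\dots,t_n)$ of $X$ at $x$, defined over $K'$, together with radii $r_v\in(0,1]$, almost all equal to $1$. We require that, for every $v$, the map $\varphi$ be analytic on $\{\|t\|_v<r_v\}$ and satisfy $d_v(\varphi(t),x)\le\|t\|_v/r_v$ there. The \emph{size} of the chart is $\sum_vn_v\log(1/r_v)$.
\end{definition}

\begin{lemma}\label{lem:chart}
Every point $x$ has a chart of size at most $Ch(x)$. In the group case, if $x$ has a chart of size $e$ and $g\in S^R$, then $gx$ has a chart of size at most $e+CR$.
\end{lemma}

\begin{proof}
The first assertion is a form of Eisenstein's theorem. Cover $X$ by finitely many open sets, each lying in a standard affine space and cut out by $N-n$ polynomials with a nonvanishing Jacobian minor $J$. Use the remaining $n$ coordinates, centered at $x$, as parameters. By the implicit function theorem with its usual estimates, we may take
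\[
r_v=c_v\min\{1,|J(x)|_v\}^2\max\{1,\|x\|_v\}^{-C}.
\]
Here $c_v$ depends only on the place of $K$, and it equals $1$ for almost all places. The height of $J(x)$ is $O(h(x))$, so the product formula gives the bound. For the second assertion, use $g\circ\varphi$ with radii $\Lambda_v^{-R}r_v$.
\end{proof}

\section{Construction of subvarieties through small points}\label{sec:construction}

\subsection{Interpolation determinants}

Let $1\le q\le n$. We say that $\Omega\subseteq X(\Qbar)$ is \emph{$q$-bounded} if there are a good place $w$ of $K$ and a finite extension $E/K_w$ with the following property: all $K$-conjugates of all points of $\Omega$ lie in a finite union of compact $q$-dimensional $E$-analytic submanifolds of $X(E)$. The set of points of degree at most $d$ is $n$-bounded, because $K_w$ has only finitely many extensions of degree at most $d$.

We consider ample $\mathbf{Q}$-divisors and heights of the form
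\begin{equation}\label{eq:L}
L=\sum_g a_g\,g^*H,\qquad h_L=\sum_g a_g\,h\circ g.
\end{equation}
Here $g$ runs over the words of length at most $m$ in $S$, the $a_g$ are nonnegative rational numbers, and $a_{\id}\ge1$.

\begin{proposition}\label{prop:rank}
Let $\Omega$ be $q$-bounded. There is a constant $C$, depending only on $X$, $H$, $S$ and $\Omega$, with the following property. Let $m,\tau\ge1$ be integers and let $L$ be as in \eqref{eq:L}. Let $\Sigma\subseteq\Omega$ be a finite set of points that satisfy $h_L\le T$ and have charts of size at most $e$. Then, for all sufficiently large and divisible $k$, the rank $\rho$ of the map
\[
H^0(X,kL)\longrightarrow\bigoplus_{x\in\Sigma}\cO_X(kL)\otimes\cO_{X,x}/\mathfrak m_x^{\tau k}
\]
satisfies
\[
\rho\le C\,k^n\,\tau^{n-q}\big(T+\tau(m+e)\big)^q.
\]
\end{proposition}

\begin{proof}
We may assume that $\Sigma\ne\varnothing$. Then $\sum a_g\le T$, since $h\ge1$. Let $K'\supseteq K$ be a number field over which the points and their charts $\varphi_x$ are defined. Write $r_{x,v}$ for the radii.

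\emph{Step 1: the determinant.} The words $g$ with $a_g>0$ embed $X$ in a product of copies of $\bP^N$. So for large and divisible $k$, the space $H^0(X,kL)$ is spanned by the \emph{monomials} $\prod_g g^*M_g$, where $M_g$ is a monomial of degree $ka_g$ in the coordinates $z_0,\dots,z_N$.

For each $x$ and $g$, choose a coordinate that does not vanish at $gx$. This trivializes $kL$ near $x$. For $\nu\in\bZ_{\ge0}^n$ with $|\nu|<\tau k$, let $\ell_{x,\nu}$ be the functional that takes the coefficient of $t^\nu$ in the chart $\varphi_x$. Go through these functionals in order of increasing $|\nu|$, and keep those that are linearly independent of their predecessors. This leaves $\rho$ functionals. Choose $\rho$ monomials on which they have a nonzero determinant $\delta\in K'$.

Multiply the trivialization at $x$ by a power series with constant term $1$. This adds to $\ell_{x,\nu}$ a combination of functionals of smaller order, and each of those is a combination of retained functionals of smaller order. So $\delta$ does not change. Thus $\delta$ depends on the trivializations only through their values at the points of $\Sigma$.

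For a place $v$, let $\delta_v$ be the determinant obtained by choosing, for each $x$ and $g$, a coordinate of maximal $v$-adic modulus at $gx$. By the previous paragraph and the product formula, $-\sum_vn_v\log|\delta_v|_v$ is the sum, over the retained pairs $(x,\nu)$, of $k\sum_ga_g(h(gx)-1)$. Hence
\begin{equation}\label{eq:lower}
\sum_vn_v\log|\delta_v|_v\ge-\rho kT.
\end{equation}

\emph{Step 2: a bound at every place.} Let $\epsilon_v=1$ at finite places, and let $\epsilon_v$ be a small fixed constant at infinite places. On the polydisc of radius $\epsilon_v\Lambda_v^{-m}r_{x,v}$, each $g\varphi_x(t)$ is at distance less than $\epsilon_v$ from $gx$. So the trivialized monomials are bounded there by $1$ if $v$ is finite, and by $2^{kT}$ if $v$ is infinite. Cauchy's inequalities give
\begin{equation}\label{eq:upper}
\log|\delta_v|_v\le\tau k\sum_{(x,\nu)}\log\frac{\Lambda_v^m}{\epsilon_vr_{x,v}}+
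\begin{cases}0&\text{if $v$ is finite,}\\ \rho\log\rho+\rho kT\log2&\text{if $v$ is infinite,}\end{cases}
\end{equation}
where the sum is over the $\rho$ retained pairs.

\emph{Step 3: a gain above $w$.} Let $p$ be the residue characteristic of $w$. By compactness, there are finitely many rigid polydiscs $\cU_i=\{\|y\|\le1\}$ in $X_E$, of chordal diameter less than $1$, such that the sets
\[
\{y\in\cU_i(E):\|y\|\le|p|,\ y_{q+1}=\dots=y_n=0\}
\]
cover the submanifolds containing $\Omega$. There is also $\epsilon\in(0,1)$ such that the chordal ball of radius $\epsilon$ about any point of the $i$-th set lies in $\{y\in\cU_i:\|y\|\le|p|\}$. These data depend only on $\Omega$.

Let $v\mid w$, and assign each $x\in\Sigma$ to one of these sets. Since $w$ is good, $g(\cU_i)$ has diameter less than $1$ for every word $g$. So a single coordinate has maximal modulus on all of $g(\cU_i)$, and we use it to compute $\delta_v$. On $\cU_i$, every monomial is then a power series $\sum_\beta c_{i,\beta}y^\beta$ with $|c_{i,\beta}|\le1$.

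Suppose that $x$ is assigned to $\cU_i$. The coefficient of $t^\nu$ in $y^\beta\circ\varphi_x$ vanishes unless
\begin{equation}\label{eq:admissible}
\beta_{q+1}+\dots+\beta_n<\tau k.
\end{equation}
By Cauchy's inequality, its modulus is at most $|p|^{|\beta|}(\epsilon r_{x,v})^{-\tau k}$. Let $\sigma$ be the minimum of $\sum|\beta|$ over all sets of $\rho$ distinct pairs $(i,\beta)$ satisfying \eqref{eq:admissible}. Expanding $\delta_v$ by the Cauchy--Binet formula, we obtain
\begin{equation}\label{eq:gain}
\log|\delta_v|_v\le\tau k\sum_{(x,\nu)}\log\frac1{\epsilon r_{x,v}}-\sigma\log p.
\end{equation}

\emph{Step 4: conclusion.} The number $\sum_{v\mid w}n_v$ is positive and independent of $K'$. Also $\log\rho\le k$ for large $k$. So \eqref{eq:lower}, \eqref{eq:upper} and \eqref{eq:gain} yield
\[
\sigma/\rho\le Ck\big(T+\tau(m+e)\big).
\]
In a set of pairs realizing $\sigma$, at least half satisfy $|\beta|\le2\sigma/\rho$. By \eqref{eq:admissible},
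\[
\rho/2\le C(2\sigma/\rho+1)^q(\tau k)^{n-q}.
\]
The proposition follows.
\end{proof}

\subsection{A zero estimate}

The next proposition uses the differentiation argument of \cite{ELN96}. We need a form in which degrees are bounded by the volume lost in imposing the conditions, and not by the volume of $L$.

\begin{proposition}\label{prop:zero}
Suppose that $X$ is connected. Let $L$ be an ample $\bQ$-divisor, $\Sigma\subset X$ a finite set, and $\tau\ge1$ an integer. Suppose that for $0\le i\le n$ and all large and divisible $k$, vanishing to order $k(\tau+n-i)$ along $\Sigma$ imposes at most $\Delta k^n/n!$ conditions on $H^0(X,k(L+iH))$. Then $\Sigma$ is covered by finitely many irreducible subvarieties $Y_j$ such that
\[
\sum_jL^{\dim Y_j}\cdot Y_j\le2n\Delta,
\]
and at most $2n\Delta/\tau^n$ of them are points.
\end{proposition}

\begin{proof}
If $L^n\le\Delta$, we take $X$ itself. So assume that $L^n>\Delta$.

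Put $A_i=k(L+iH)$. Let $W_i\subseteq H^0(X,A_i)$ be the subspace defined by the vanishing conditions, with base ideal $\mathfrak b_i$ and base locus $B_i$. Let $\pi\colon X'\to X$ be a log resolution of these ideals. Write $\pi^*A_i=F_i+N_i$, where $F_i$ is free and $\mathfrak b_i\cO_{X'}=\cO_{X'}(-N_i)$.

On the blow-up of $\Sigma$, the space $W_i$ is the complete linear system of the $k$-th multiple of a $\bQ$-divisor of volume at least $(L+iH)^n-\Delta>0$. The volume of a big divisor is the limit of the normalized moving self-intersection numbers of its sufficiently divisible multiples \cite[Theorem~11.4.11]{Laz04}. So we can fix $k$ such that, for all $i$, we have $W_i\ne0$ and
\begin{equation}\label{eq:deficit}
\sum_{j=0}^{n-1}A_i^j\cdot\pi_*\big(F_i^{\,n-1-j}\cdot N_i\big)=A_i^n-F_i^n\le2\Delta k^n.
\end{equation}

Since $H^1(X,H)=0$, the Atiyah sequence shows the following: for any line bundle $A$, each section of $T_X\otimes H$ is the symbol of a first-order differential operator $A\to A\otimes H$. Suppose that a section in $W_i$, with $i<n$, has order $j\le k$ at a point $z$. Apply $j$ suitable operators of this kind, and multiply by $k-j$ sections of $H$. The result is a section in $W_{i+1}$ that does not vanish at $z$. Thus all sections in $W_i$ have order greater than $k$ along $B_{i+1}$. In particular, $B_{i+1}\subseteq B_i$.

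For $x\in\Sigma$, choose irreducible components $Y^{(i)}$ of $B_i$ with
\[
x\in Y^{(n)}\subseteq\dots\subseteq Y^{(0)}\subsetneq X.
\]
Two consecutive ones coincide. So $x$ lies on a common component $Y$ of $B_i$ and $B_{i+1}$, for some $i<n$.

Let $j=\dim Y$. The class $\pi_*(F_i^{\,n-1-j}\cdot N_i)$ is represented by an effective $j$-cycle. The coefficient of $Y$ in this cycle is the Samuel multiplicity of $\mathfrak b_i\cO_{X,Y}$ \cite[\S4.3]{Ful98}. It is at least $k^{n-j}$, and at least $(k\tau)^n$ if $Y=\{x\}$. So $Y$ contributes at least $k^nL^j\cdot Y$ to the left-hand side of \eqref{eq:deficit}, and at least $k^n\tau^n$ if it is a point. Summing over $0\le i<n$ gives both bounds.
\end{proof}

\subsection{Slow subvarieties}

Fix $a\ge1$, and fix a rational number $\theta$ with $a<\theta<b$.

\begin{proposition}\label{prop:slow}
Let $\Omega$ be $q$-bounded. There are constants $C_1,\Lambda>1$ with the following property. Let $m,\tau\ge1$ be integers, and let $\Sigma\subseteq\Omega$ be a finite set of points that satisfy $h\le T$ and $\hh_a\le\Lambda^{-m}$ and have charts of size at most $e$. Put
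\[
\Delta\coloneqq C_1\tau^{n-q}\big(T+\tau(m+e)\big)^q,
\]
and assume that $m\ge C_0\log(2+\Delta)$. Then $\Sigma$ is covered by $a$-slow subvarieties of total degree at most $\Delta$, of which at most $\Delta/\tau^n$ are points.
\end{proposition}

\begin{proof}
Let $L=H+\theta^{-m}P^mH$. The divisors $L+iH$, for $0\le i\le n$, have the form \eqref{eq:L}. By \eqref{eq:growth}, their heights are at most $CT$ on $\Sigma$, with $C$ independent of $m$. Apply Proposition \ref{prop:rank} to them, and then Proposition \ref{prop:zero} to each component of $X$. For a suitable $C_1$, we obtain subvarieties $Y_j$ covering $\Sigma$ with $\sum L^{\dim Y_j}\cdot Y_j\le\Delta$, of which at most $\Delta/\tau^n$ are points.

Since $L-H$ is nef, their total degree is at most $\Delta$. If $\dim Y_j\ge1$, then $\gamma=H^{\dim Y_j-1}\cdot Y_j$ satisfies $L\cdot\gamma\le\Delta$. So $Y_j$ is $a$-slow by Lemma \ref{lem:liouville}.
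\end{proof}

\begin{theorem}\label{thm:count}
Let $S$ be any nonempty finite family of endomorphisms of $X$. For all $a\ge1$ and $d\ge1$ there is $C$ such that, for $T\ge2$, the set
\[
\big\{x\in X(\Qbar):[\bQ(x):\bQ]\le d,\ h(x)\le T,\ \hh_a(x)\le T^{-C}\big\}
\]
is covered by $a$-slow subvarieties of total degree at most $CT^n$.
\end{theorem}

\begin{proof}
The set is finite by Northcott's theorem. Apply Proposition \ref{prop:slow} with $q=n$, $\tau=1$, $e=O(T)$ (Lemma \ref{lem:chart}) and $m=\lceil C_2\log T\rceil$. Then $\Delta\le C(T+m)^n$, so the condition on $m$ holds once $C_2$ is large. Finally, $\Delta=O(T^n)$ and $\Lambda^{-m}\ge T^{-C}$.
\end{proof}

\section{Canonical heights for group actions}\label{sec:groups}

From now on we are in the group case, except in the proof of Corollary \ref{cor:sparse}.

\subsection{The Northcott property}\label{sub:criterion}

\begin{lemma}\label{lem:fixed}
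Every nonzero closed convex $G$-stable subcone of $\cF_1$ contains a nonzero $G$-fixed class.
\end{lemma}

\begin{proof}
By Brouwer's theorem, the subcone contains $\gamma\ne0$ with $|S|^{-1}\sum_ss_*\gamma=\rho\gamma$ for some $\rho>0$. We have $\rho\le1$, since $\gamma\in\cF_1$. Let $\mathcal C$ be the smallest face of $\NE(X)$ containing $\gamma$. Then $\gamma$ lies in its relative interior. The face contains every $s_*\gamma$, so it is $G$-stable.

Let $\mathcal C^\vee$ be the dual cone, taken in the dual of the span of $\mathcal C$. The Koszul--Vinberg function
\[
\psi(u)=\log\int_{\mathcal C^\vee}e^{-\xi(u)}\,d\xi
\]
is strictly convex on the relative interior of $\mathcal C$, by H\"older's inequality. It satisfies
\[
\psi(s_*u)=\psi(u)-\log|\det s_*|,\qquad\psi(\rho u)=\psi(u)-\dim\mathcal C\cdot\log\rho.
\]
As $S=S^{-1}$, the average of the $\psi(s_*\gamma)$ equals $\psi(\gamma)$. Convexity gives $\psi(\rho\gamma)\le\psi(\gamma)$. So $\rho=1$ and equality holds. By strict convexity, all the $s_*\gamma$ equal $\gamma$.
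\end{proof}

\begin{proposition}\label{prop:criterion}
Conditions \emph{(a)} and \emph{(b)} of Theorem \ref{thm:A}\emph{(1)} are equivalent.
\end{proposition}

\begin{proof}
Assume (a). By Lemma \ref{lem:fixed}, $\cF_1\cap\Mov(X)=\{0\}$. The slices of these two cones by $\{H\cdot\gamma=1\}$ are therefore disjoint compact convex sets. So some divisor $D$ is positive on $\Mov(X)\backslash\{0\}$ and negative on $\cF_1\backslash\{0\}$. The movable cone is dual to the pseudoeffective cone \cite{BDPP13}. Hence $D$ is big, and we may take it to be effective. Put
\[
Z\coloneqq\bigcap_{g\in G}g^{-1}(\operatorname{Supp}D).
\]
Finitely many $g$ suffice in this intersection.

Suppose that (b) fails for this $Z$. Then there are $x_i\notin Z$ with $h(x_i)>i\,(\hh_G(x_i)+1)$. After passing to a subsequence, there is one $g$ with $gx_i\notin\operatorname{Supp}D$ for all $i$, and $h_B(x_i)/h(x_i)$ converges for every divisor $B$. The limit vanishes for numerically trivial $B$ and is nonnegative for ample $B$. So it equals $B\cdot\gamma$ for a class $\gamma\in\NE(X)$ with $H\cdot\gamma=1$.

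Since $\hh_G(x_i)/h(x_i)\to0$, the class $\gamma$ is orthogonal to $V^{>1}$. So $g_*\gamma\in\cF_1\backslash\{0\}$, and $g^*D\cdot\gamma<0$. But $h_{g^*D}(x_i)$ is bounded below, which gives $g^*D\cdot\gamma\ge0$. This contradiction proves (b).

Assume (b). By \eqref{eq:growth}, there is $k$ with $P^kh\ge2h-C$ outside $Z$. Restricting to curves not contained in $Z$, we get $P^kH\cdot\gamma\ge2H\cdot\gamma$ for all $\gamma\in\Mov(X)$. So no nonzero movable class is fixed.
\end{proof}

\subsection{Orbits that avoid slow curves}

\begin{theorem}\label{thm:orbit}
Let $x\in X(\Qbar)$ and $a=\alpha_G(x)$. Then either $G$ acts on $\overline{Gx}$ through a virtually abelian group, or $x$ lies on an $a$-slow curve contained in $\overline{Gx}$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to a dense orbit.} We may assume that the orbit is infinite. The group $G$ permutes the components of $Y=\overline{Gx}$ transitively, and $x$ is a smooth point of $Y$. Functorial resolution gives an equivariant morphism $\pi\colon Y'\to Y$ that is an isomorphism over the smooth locus. It also gives an ample divisor $l\pi^*H-E'$, with $E'$ effective, invariant, and supported over the singular locus. On the orbit, the height of this divisor is comparable to $h$. So $\alpha_G(x)$ is unchanged, and $a$-slow curves through $x$ in $Y'$ map to such curves in $Y$.

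We may thus assume that $Gx$ is dense in $X$. We also assume that no $a$-slow curve passes through $x$, and hence through any point of $Gx$. We must show that $G$ acts through a virtually abelian group.

\emph{Step 2: $p$-adic flows.} Enlarge $K$ so that $x\in X(K)$. Choose a good place $w$ with $K_w=\bQ_p$ and $p\ge5$. Identify the residue disc of $x$ in $X(\bQ_p)$ with $\cU=\bZ_p^n$, by dividing integral local coordinates by $p$. The elements acting trivially on the points of $X$ modulo $p^2$ form a subgroup $G_0$ of finite index. They act on $\cU$ by power series in $\bZ_p\langle y\rangle^n$ that are congruent to the identity modulo $p$. In particular, they are isometries of $\cU$.

By \cite{Poo14}, for such a series $g$, the map $(u,y)\mapsto g^u(y)$ is given by a series in $\bZ_p\langle u,y\rangle^n$. It is the flow of an analytic vector field $\xi_g$. Let $\mathcal D_y\subseteq T_y\cU$ be the span of the vectors $\xi_g(y)$, for $g\in G_0$. This family of subspaces is invariant under $G_0$. Approximating $u\in\bZ_p$ by integers, we get $\mathcal D_{g^uy}\subseteq(g^u)_*\mathcal D_y$. Replacing $u$ by $-u$ gives equality.

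Let $q=\dim\mathcal D_x$. Then $q\ge1$, since the orbit is infinite. Choose $g_1,\dots,g_q\in G_0$ whose vector fields span $\mathcal D_x$. After replacing them by suitable $p$-power iterates, the map
\[
\Phi\colon\bZ_p^q\to\cU,\qquad\Phi(u)=g_1^{u_1}\cdots g_q^{u_q}(x),
\]
is a bi-Lipschitz analytic embedding. Let $\cM$ be its image. By invariance, $\mathcal D$ has dimension $q$ along $\cM$ and contains $T\cM$. So every $\xi_g$ is tangent to $\cM$.

Take a small ball $\cU'$ about $x$ in which $\cM$ is cut out by convergent power series. A finite-index subgroup $G_1\le G_0$ preserves $\cU'$ and is congruent to the identity modulo $p$ in rescaled coordinates on $\cU'$. Let $g\in G_1$. By \cite{Poo14} again, the equations of $\cM$ evaluated at $g^u(x)$ are convergent power series in $u\in\bZ_p$. They vanish for small $u$, and therefore identically. So $G_1x\subseteq\cM$. It follows that $Gx$ lies in finitely many translates of $\cM$. Thus $Gx$ is $q$-bounded.

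\emph{Step 3: growth of the orbit.} We claim that
\begin{equation}\label{eq:ball}
|S^Rx|\le CR^q\qquad(R\ge1).
\end{equation}
By Lemma \ref{lem:growth}, $\hh_a$ vanishes on $Gx$. On $S^Rx$ we have $h\le C^R$, and there are charts of size $O(R)$ by Lemma \ref{lem:chart}. Apply Proposition \ref{prop:slow} with
\[
\Sigma=S^Rx,\qquad T=\tau=\lceil C^R\rceil,\qquad e=O(R),\qquad m=C_3R.
\]
Then $\Delta=C_1\tau^n(1+m+e)^q$, so the condition on $m$ holds if the integer $C_3$ is large. No $a$-slow subvariety of positive dimension meets $Gx$. Hence $|\Sigma|\le\Delta/\tau^n=O(R^q)$.

\emph{Step 4: commutators.} Let $f,g\in G_0$. Suppose that $\eta=[\xi_f,\xi_g]$ does not vanish identically on $\cM$. Then $\|\eta\circ\Phi\|$ is bounded below on some ball $\mathcal B\subseteq\bZ_p^q$. Put
\[
\kappa_r=f^{p^r}g^{p^r}f^{-p^r}g^{-p^r}.
\]
Expanding the flows, we have, uniformly on $\cU$,
\[
\kappa_r(y)\equiv y\pm p^{2r}\eta(y)\pmod{p^{3r}}.
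\]
So all powers of the isometry $\kappa_r$ move points by at most $p^{-2r}$. For large $r$, it fixes no point of $\Phi(\mathcal B)$. It has no periodic point there either, because a nonzero convergent series in $u$ has only finitely many zeros in $\bZ_p$.

Fix an integer $J\ge1$, and consider the points
\[
\kappa_r^{\,j}\,\Phi(u),\qquad0\le j<J,\quad u\in\mathcal B\cap\{0,1,\dots,Jp^r\}^q.
\]
They are pairwise distinct when $r$ is large. Indeed, $\kappa_r^{\,j}\Phi(u)=\kappa_r^{\,j'}\Phi(u')$ implies $\|u-u'\|\le Cp^{-2r}$. Since the entries of $u-u'$ are integers of absolute value at most $Jp^r$, this forces $u=u'$. Then $j=j'$.

There are at least $cJ(Jp^r)^q$ such points, and they lie in $S^Rx$ with $R\le CJp^r$. The constants $c$ and $C$ do not depend on $J$ or $r$. For large $J$, this contradicts \eqref{eq:ball}.

Hence the vector fields $\xi_f$ and $\xi_g$ commute on $\cM$. Their flows commute at each point of $\cM$ for small times, and so for all times by analyticity. Thus the commutator of $f$ and $g$ fixes $G_1x\subseteq\cM$ pointwise. This set is Zariski dense in the component of $X$ containing $x$. So $G_0$ acts on that component through an abelian group. The intersection of the conjugates of $G_0$ has finite index in $G$, and it acts on all of $X$ through an abelian group.
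\end{proof}

\subsection{Groups of semisimple type}

Call a $G$-stable subspace $W\subseteq\N^1(X)_\bQ$ \emph{admissible} if it contains an ample class and the Zariski closure of $G$ in $\GL(W)$ has semisimple identity component.

\begin{lemma}\label{lem:bounded}
Suppose that $X$ has an admissible subspace $W$. Then the $G$-translates of a null curve $\Gamma$ have bounded degree.
\end{lemma}

\begin{proof}
Let $F\subseteq W^\vee$ be spanned by the classes of the curves $g\Gamma$, and let $G_F$ be the image of $G$ in $\GL(F)$. It preserves a lattice. Let $g_k$ be the product of $k$ independent uniformly distributed elements of $S$. All the $g\Gamma$ are null, so the expected norm of $g_k$ on $F$ is $e^{o(k)}$. With probability at least $1/2$, the image of $g_k$ therefore lies in a set of $e^{o(k)}$ matrices. By the Cauchy--Schwarz inequality, the walk on $G_F$ is at the identity at time $2k$ with probability $e^{-o(k)}$.

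By Kesten's criterion \cite{Kes59}, $G_F$ is amenable. By the Tits alternative \cite{Tit72}, it is virtually solvable. Its Zariski closure has semisimple identity component, so $G_F$ is finite.
\end{proof}

\begin{proposition}\label{prop:ss}
Suppose that $W$ is admissible, that $Gx$ is Zariski dense, and that $\alpha_G(x)=1$. Then $G$ acts on $W$ through a finite group.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The conclusion is clear if $G$ acts through a virtually abelian group. So by Theorem \ref{thm:orbit}, we may assume that a null curve $\Gamma$ passes through $x$.

By Lemma \ref{lem:bounded}, the closure $\mathcal T$ of $\{g\Gamma:g\in G\}$ in the Chow variety is projective. It parametrizes a $G$-stable family of connected null $1$-cycles, which cover $X$ because $Gx$ is dense. Call two points equivalent if a chain of these cycles joins them. By \cite[Theorem~IV.4.16]{Kol96}, there is a proper morphism from a dense open subset of $X$ whose fibers are equivalence classes, and in which chains of bounded length suffice. Its general fiber $F$ is irreducible, of some dimension $r\ge1$.

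We claim that $F$ is null. Fix $z\in F$, and let $Z_j$ be the closed set of points joined to $z$ by at most $j$ cycles. Suppose that all curves in $Z_j$ are null. A curve in $Z_{j+1}$ lies either in one cycle of $\mathcal T$, or in the union of a one-parameter family of cycles meeting $Z_j$. After base change, the total space of such a family is a union of irreducible fibered surfaces. One of them has a multisection that maps into $Z_j$. The others are linked to it through common multisections, because the cycles are connected.

On a resolution of one of these surfaces, a multisection $\Gamma_1$ plus a large multiple of a fiber $\Gamma_2$ is big. So for each curve $\Gamma'$ on the surface there is $C$ such that
\[
A\cdot\Gamma'\le C\,(A\cdot\Gamma_1+A\cdot\Gamma_2)\qquad\text{for all nef }A.
\]
Taking for $A$ the pullbacks of the $P^kH$, we see that nullity passes from one surface to the next. Hence all curves in $Z_{j+1}$ are null, and the claim follows.

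The group $G$ acts biregularly on the closure, in the Chow variety, of the set of general fibers. Let $Y$ be a functorial resolution of this closure. Then $\dim Y=n-r$, and we have an equivariant dominant rational map $\pi\colon X\dashrightarrow Y$. Its domain is invariant, and so contains $Gx$. On this domain, $\pi$ increases ample heights by at most a constant factor. Thus $\pi(x)$ has a dense orbit and $\alpha_G(\pi(x))=1$.

Let $\mathcal Z\subset Y\times X$ be the universal cycle. Let $W_Y\subseteq\N^1(Y)_\bQ$ be spanned by the exceptional divisors of the resolution and by the classes
\[
\mathrm{pr}_{Y*}\big(\mathcal Z\cdot\mathrm{pr}_X^*(B_0\cdots B_r)\big),\qquad B_0,\dots,B_r\in W.
\]
These classes include the pullback of a Chow polarization, so $W_Y$ contains an ample class. Moreover, $W_Y$ is a quotient of the direct sum of $\operatorname{Sym}^{r+1}W$ and a finite permutation representation. So $W_Y$ is admissible. By induction, $G$ acts on it through a finite group.

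Let $g\in G$ preserve every component of $X$. The product formula \cite{DN11} states that
\[
\lambda_1(g)=\max\Big\{\lambda_1(g|_Y),\ \lim_{k\to\infty}\big((g^k)^*H\cdot H^{r-1}\cdot F\big)^{1/k}\Big\}.
\]
The first term equals $1$ by the previous paragraph. The second equals $1$ by the claim and Lemma \ref{lem:bounded}. By Kronecker's theorem, all eigenvalues of elements of $G$ on $W$ are therefore roots of unity. So the image of $G$ in $\GL(W)$ is virtually unipotent. As $W$ is admissible, this image is finite.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:A} and Corollaries \ref{cor:ss}, \ref{cor:KSC} and \ref{cor:sparse}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We have $\hh_G=O(h)$ by \eqref{eq:weil}, and Lemma \ref{lem:growth} describes the zero locus. The equivalence in (1) is Proposition \ref{prop:criterion}. Under (b), the Northcott property follows from that of $h$. A point with finite orbit has $\alpha_G=1$. Conversely, let $x\notin Z$ satisfy $\hh_G(x)=0$. Then $Gx$ avoids $Z$ and consists of zeros of $\hh_G$ of bounded degree, so it is finite.

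Parts (2) and (3) are the case $a=1$ of Theorems \ref{thm:count} and \ref{thm:orbit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ss}]
Let $\pi\colon Y'\to Y=\overline{Gx}$ and $E'$ be as in Step 1 of the proof of Theorem \ref{thm:orbit}. The span of $\pi^*\N^1(X)_\bQ$ and $E'$ is admissible. If $\hh_G(x)=0$, then Proposition \ref{prop:ss} shows that the class of $H|_Y$ has a finite orbit. The sum of this orbit is ample and fixed.

Conversely, suppose that $G$ fixes the class of an ample divisor $A$ on $Y$, and normalize $h_A\ge1$. For $s\in S$, the divisor $\pi^*(s^*A-A)$ is numerically trivial. So $h_A\circ s\le h_A+C\sqrt{h_A}$ on $Gx$. It follows that $h_A=O(R^2)$ on $S^Rx$, and hence $\alpha_G(x)=1$.

For the last assertion, recall that the stabilizer of an ample class has finite image in $\GL(\N^1(X)_\bR)$, by the Hodge index theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KSC}]
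We have $\alpha_G(x)\le\lambda(G)$ by Lemma \ref{lem:growth}. By Theorem \ref{thm:orbit}, some curve $\Gamma$ through $x$ satisfies $\delta_G(\Gamma)\le\alpha_G(x)$. This proves the first assertion.

For $a<\lambda(G)$, the $a$-slow curves span a $G$-stable subspace of $\N_1(X)_\bQ$. It is a proper subspace, since it is orthogonal to $V^{>a}$. If the action is irreducible, it is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sparse}]
Take $S=\{f\}$, so that $\alpha=\alpha_f$. Choose $a\in[1,\lambda_1(f))$ such that no eigenvalue of $f^*$ on $V$ has modulus in $(a,\lambda_1(f))$. By Lemma \ref{lem:growth}, $\alpha_f(x)<\lambda_1(f)$ implies $\hh_a(x)=0$. Now apply Theorem \ref{thm:count}. In the irreducible case there are no $a$-slow curves, as in the previous proof. So all the subvarieties are points.
\end{proof}

\end{document}
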